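\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}{Remark}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\dil}{\mathsf{dil}}
\newcommand{\val}{\mathsf{val}}

\title{The Exact Cost of Replacing Queries by Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
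\maketitle

\begin{abstract}
We determine the optimal exponent for simulating a $q$-query property tester,
or any robust local algorithm, from uniformly random samples. This answers a
question of Dall'Agnol, Gur and Lachish. For constant $q\geq3$, a constant-size
alphabet and error probability $1/3$, we show that $O(n^{1-1/(2q-3)})$ samples
suffice even for adaptive algorithms, and that no smaller exponent does. For
all other error probabilities, the exponent is determined by a finite game on a
path. It follows that $q$-query relaxed locally decodable codes have length
$\Omega(k^{1+1/(2q-4)})$, which improves on the exponent
$1+1/((2+\varepsilon)q)$ of Goldberg, Gur and Saraogi. The new exponent is
optimal for non-adaptive decoders when symbols may have polylogarithmically many
bits.

The proof applies birthday-paradox lemmas to fractional matchings of accepting
runs, which we separate into dilute and concentrated runs. A similar distinction appears in Fei's
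analysis of square-freeness testing.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a finite alphabet and let $\Pi\subseteq\Sigma^n$ be a property.
An $\varepsilon$-tester for $\Pi$ \cite{GGR98} reads a few symbols of an unknown
string. It must accept members of $\Pi$, and reject strings at Hamming distance
at least $\varepsilon n$ from $\Pi$, each with probability at least $2/3$. The
tester is \emph{sample-based} \cite{GR16} if it has no control over what it
reads and is simply shown a random set of coordinates.

Every tester with a constant number $q$ of queries can be turned into a
sample-based tester with $n^{1-\Omega(1)}$ samples, at the price of a slightly
larger proximity parameter \cite{FLV15,DGL23}. The same transformation applies
to local decoders, and it underlies the known polynomial lower bounds for
relaxed locally decodable codes. Dall'Agnol, Gur and Lachish
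\cite[Open Question 3]{DGL23} asked for its optimal sample complexity. Recent
work \cite{GGS26a,Car26,GGS26b} has located the exponent at $1-\Theta(1/q)$ in
the main special cases. In this paper, we find it exactly, for every $q$.

\begin{theorem}[Informal]\label{thm:informal}
Fix $q\geq3$. Every $q$-query tester over a constant-size alphabet can be turned
into a sample-based tester with $O(n^{1-1/(2q-3)})$ samples. The exponent cannot
be lowered.
\end{theorem}

\subsection{Robust Local Algorithms}

We work in the framework of \cite{DGL23}, keeping the two acceptance
probabilities as parameters. Throughout the paper, $q\geq2$, $\delta\in(0,1)$
and $0<s<c\leq1$ are constants, and $|\Sigma|\geq 2$.

\begin{definition}
Let $\cY,\cN\subseteq\Sigma^n$. A randomized algorithm is a
\emph{$(q,\delta,c,s)$-robust algorithm} for $(\cY,\cN)$ if it makes at most $q$
(possibly adaptive) queries and
\begin{enumerate}[label=(\arabic*)]
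\item accepts every string in $\cY$ with probability at least $c$;
\item accepts every string within distance $\delta n$ of a member of $\cN$ with
probability at most $s$.
\end{enumerate}
\end{definition}

\begin{definition}
An algorithm \emph{solves $(\cY,\cN)$ with $m$ samples} if it sees only
$(W,x|_W)$, where $W\subseteq[n]$ contains each coordinate independently with
probability $m/n$, and it accepts every $x\in\cY$ and rejects every $x\in\cN$
with probability at least $2/3$.
\end{definition}

An $\varepsilon$-tester for $\Pi$ is a robust algorithm with $\cY=\Pi$ and with
$\cN$ the set of $(\varepsilon+\delta)$-far strings. Solving this pair is the
same as $(\varepsilon+\delta)$-testing $\Pi$. Our answer is expressed through
the following game.

\begin{definition}\label{def:game}
A \emph{pattern} on $L$ levels is a set $\pi\subseteq[L]$ with $|\pi|\leq q$.
For $r\in\{0,\dots,L-1\}$, the pattern \emph{covers link $r$} if
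$\{r,r+1\}\subseteq\pi\cup\{0\}$. Let
\[
\sigma_q(L):=\max_{\cD}\ \min_{0\leq r<L}\
\bP_{\pi\sim\cD}\big[\pi\text{ covers link }r\big],
\]
where $\cD$ ranges over distributions of patterns. Finally, let
\[
\sigma:=1-s/c\qquad\text{and}\qquad N=N(q,c,s):=\max\{L:\sigma_q(L)>\sigma\}.
\]
\end{definition}

The value $\sigma_q(L)$ is the optimum of a finite linear program. The next
proposition, proved in Appendix~\ref{app:game}, evaluates $N$ in the standard
case and pins it down to two values in general.

\begin{proposition}\label{prop:game}
We have $N\geq q$ and $\lceil(q-1)/\sigma\rceil-1\leq N\leq\lceil(q-1)/\sigma\rceil$.
If $(c,s)=(2/3,1/3)$, then $N=2$ for $q=2$ and $N=2q-3$ for $q\geq3$.
\end{proposition}

To treat both kinds of algorithm together, we set $B:=q$ for non-adaptive
algorithms and $B:=q|\Sigma|^{q-1}$ for adaptive ones. Constants hidden by
asymptotic notation depend only on $q,\delta,c,s$.

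\begin{theorem}[Formal version of Theorem~\ref{thm:informal}]\label{thm:main}
Let $N=N(q,c,s)$.
\begin{enumerate}[label=(\arabic*)]
\item Every pair $(\cY,\cN)$ with a $(q,\delta,c,s)$-robust algorithm can be
solved with
\[O\big(B^{1+1/N}\log|\Sigma|\cdot n^{1-1/N}\big)\]
samples.
\item There are $\varepsilon,\delta\in(0,1)$ such that the following holds for
every $\eta>0$. For some finite alphabet and infinitely many $n$, there is a
property that has a non-adaptive $q$-query $\varepsilon$-tester with acceptance
probabilities $(c,s)$, but cannot be $(\varepsilon+\delta)$-tested with
$n^{1-1/N-\eta}$ samples.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:steps}
The exponent is a step function of the error probability, and $1/3$ lies at the
edge of a step. For error slightly above $1/3$ we have $N=2q-1$, and for
sufficiently small error we have $N=q$ (see Appendix~\ref{app:game}).
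Theorem~\ref{thm:main} is tight on every step, endpoints included.
\end{remark}

\subsection{Additional Results}

A map $C:\{0,1\}^k\to\Sigma^n$ is a \emph{$(q,\delta,c,s)$-relaxed locally
decodable code} (RLDC) \cite{BGHSV06} if it has a $q$-query decoder, with
outputs in $\{0,1,\bot\}$, that behaves as follows on an index $i\in[k]$. Given
$C(x)$, it outputs $x_i$ with probability at least $c$. Given any word within
distance $\delta n$ of $C(x)$, it outputs $1-x_i$ with probability at most $s$.

\begin{theorem}\label{thm:rldc-lower}
Every $(q,\delta,c,s)$-RLDC satisfies
$k\leq O\big(B^{1+1/N}\log^2|\Sigma|\cdot n^{1-1/N}\big)$. In particular, over a
fixed alphabet we have $n=\Omega(k^{1+1/(N-1)})$. For $(c,s)=(2/3,1/3)$ and
$q\geq3$, this reads
\[n=\Omega\big(k^{1+1/(2q-4)}\big).\]
\end{theorem}

For three queries, the exponent rises from the $7/6-\varepsilon$ of
\cite{GGS26b} to $3/2$. For non-adaptive decoders, the bound depends on the
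alphabet only through $\log|\Sigma|$. Our last result shows that no bound of
this kind can have a better exponent.

\begin{theorem}\label{thm:rldc-upper}
Suppose $c+s\leq1$. There is $\delta>0$ such that for every $\eta>0$ and
infinitely many $k$, there is a $(q,\delta,c,s)$-RLDC with a non-adaptive
decoder, symbols of $\mathrm{polylog}(k)$ bits, and length at most
$k^{1+1/(N-1)+\eta}$.
\end{theorem}

\subsection{Related Work}

Goldreich and Ron \cite{GR16} began the systematic study of sample-based
testers. Fischer, Lachish and Vasudev \cite{FLV15} gave the first general
transformation, for non-adaptive testers, and Gur and Lachish \cite{GL21}
adapted it to RLDCs. Dall'Agnol, Gur and Lachish \cite{DGL23} handled all robust
algorithms with $n^{1-1/O(q^2\log^2q)}$ samples, and showed that
$n^{1-1/\Omega(q)}$ samples can be necessary.

The closest results are very recent. Goldberg, Gur and Saraogi \cite{GGS26a}
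proved $n\geq k^{1+1/\lceil q/\sigma\rceil-o(1)}$ for non-adaptive RLDCs with
$c=1$. Carenini \cite{Car26} obtained a near-optimal transformation for
non-adaptive testers with two-sided error. Goldberg, Gur and Saraogi
\cite{GGS26b} then proved $n=\Omega((k/\log k)^{1+1/((2+\varepsilon)q)})$ for
general RLDCs with error $1/3$. Their argument appears to carry over to adaptive
testers, so we do not regard the order of magnitude $1-\Theta(1/q)$ as new. Our
contribution is the exact exponent, for which both the algorithm and the hard
instances have to be improved. The bounds of \cite{GGS26a,GGS26b} also apply to
growing $q$, a regime we do not address.

As for constructions, RLDCs of length $k^{1+O(1/q)}$ go back to \cite{BGHSV06},
and \cite{GMWZ26} achieves length $\widetilde O(k^2)$ with three queries over a
constant-size alphabet. When $N=q$, Theorem~\ref{thm:rldc-lower} extends to
RLDCs the bound $k^{1+1/(q-1)}$ that Katz and Trevisan \cite{KT00} proved for
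ordinary locally decodable codes.

\section{Technical Overview}

\subsection{General Framework}

We use the fractional-matching viewpoint of Fei's work on testing edge distributions \cite{Fei26},
which builds on \cite{CFP24}. There, the violations of a property are arranged
into a fractional matching, and a birthday paradox shows that a sample captures
one of them. The optimal exponent for square-freeness is obtained by examining
the weights of the matching and treating \emph{dilute} and \emph{concentrated}
matchings by different arguments.

We borrow these terms for a similar distinction among the accepting runs of a robust algorithm. Their query sets
form a weighted hypergraph on $[n]$. Where it is dilute, a sample contains a
large fractional matching of accepting runs. Where it is concentrated, it lives
on few coordinates. These can be put into a \emph{kernel} whose contents we
guess, as in \cite{FLV15,GL21,DGL23}. Robustness guarantees that no guess makes
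a NO input look acceptable. To keep this guarantee for estimates made from a
sample, we need a union bound over all guesses, and hence an exponential upper
tail. The value of the sampled fractional matching has such a tail. This
statistic is the capped Horvitz--Thompson estimator of \cite{GGS26b}.

\subsection{Applying the Framework}

Let $R\approx n^{1/N}$, and sample at rate about $1/R$. Put a coordinate on
level $r$ if it is queried with probability about $R^{-r}$, and let the kernel
$K_r$ consist of the levels up to $r$. As in \cite{GGS26a}, each run is an
obstacle for only a few of the thresholds $r$. Three further ideas make the
count exact.

\begin{enumerate}
\item \emph{Anchors.} A run that meets $K_r$ only inside a smaller kernel $K_j$
does not depend on the rest of the guess. We estimate such runs separately, with
a union bound over $K_j$ alone. The thresholds obstructed by a run then turn out
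to be links covered by a single pattern (Lemma~\ref{lem:pattern}). If all $N+1$
thresholds were badly obstructed, the algorithm would supply a strategy for the
game of Definition~\ref{def:game} on $N+1$ levels.

\item \emph{A gain at the last link.} This strategy has value about $\sigma$,
which gives no contradiction when $\sigma_q(N+1)=\sigma$. That is what happens
for error $1/3$. We therefore use robustness a second time, by copying a random
set of coordinates from a YES input into a NO input. This shows that the last
link is covered strictly more often, which is enough
(Lemma~\ref{lem:concentrated}).

\item \emph{Realizing a strategy.} Conversely, any strategy on $N$ levels is a
tester for a tree of depth $N$ in which each node secret-shares its value among
its children. Samples at a rate polynomially below $1/R$ reveal nothing about
the root (Section~\ref{sec:lower}). Replacing the sharing by restrictions of a
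polynomial to lines gives the codes of Theorem~\ref{thm:rldc-upper}.
\end{enumerate}

\section{Preliminaries}

\subsection{General Notations}

\paragraph{Measures.} A \emph{measure} is a nonnegative function $\nu$ on the
subsets of $[n]$ of size at most $q$, including the empty set, with total mass
$\|\nu\|:=\sum_U\nu(U)\leq1$. We write
$\nu\langle T\rangle:=\sum_{U\supseteq T}\nu(U)$.

\paragraph{Sampling.} The set $W\subseteq[n]$ always contains each coordinate
independently with probability $p$. Logarithms are to base $2$.

\subsection{Accepting Runs}\label{subsec:runs}

We view a $q$-query algorithm as a distribution over decision trees of depth at
most $q$. For $y\in\Sigma^n$, let $\mu_y(S)$ be the probability that, on input
$y$, it queries exactly the set $S$ and accepts. Then $\mu_y$ is a measure, the
acceptance probability is $\acc(y)=\|\mu_y\|$, and $\mu_y(S)$ depends on $y$
only through $y|_S$.

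Let $w(v)$ be the probability that the chosen tree has a node querying $v$,
where a non-adaptive algorithm is represented by trees that query the same set
on all branches. Each tree mentions at most $B$ distinct coordinates, so
\begin{equation}\label{eq:weights}
\sum_{v\in[n]}w(v)\leq B,\qquad\text{and}\qquad
\mu_y\langle\{v\}\rangle\leq w(v)\quad\text{for all }y\text{ and }v.
\end{equation}

\section{Upper Bound for Robust Algorithms}\label{sec:upper}

In this section we prove Theorem~\ref{thm:main}(1). The probabilistic tools are
in Section~\ref{subsec:birthday}, and Section~\ref{subsec:cases} applies them.

\subsection{Birthday Paradox Lemmas}\label{subsec:birthday}

\begin{definition}[{cf.\ \cite{GGS26b}}]
Given a measure $\nu$ and a sample $W$, put
$X_U:=\nu(U)p^{-|U|}\mathbf 1[U\subseteq W]$. For $\Gamma>0$, let
$\val_\Gamma(\nu,W)$ be the maximum of $\sum_U\lambda_U$ over all fractional
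matchings $\lambda$ such that
\[
0\leq\lambda_U\leq X_U\ \text{ for all }U,\qquad
\sum_{U\ni v}\lambda_U\leq\Gamma\ \text{ for all }v\in[n].
\]
\end{definition}

This value can be computed from the numbers $\nu(U)$ with $U\subseteq W$.
Versions of the next two lemmas appear in \cite{GGS26b}. We include short proofs
of the forms that we need. The first counts disjoint tuples, as in
\cite{ET90,JR04}.

\begin{lemma}\label{lem:upper-tail}
For every measure $\nu$ and all $\alpha,\Gamma>0$,
\[
\bP\big[\val_\Gamma(\nu,W)\geq\|\nu\|+2\alpha\big]
\leq(1+\alpha)^{-\lfloor\alpha/(q\Gamma)\rfloor}.
\]
\end{lemma}

\begin{proof}
Let $t=\lfloor\alpha/(q\Gamma)\rfloor$. Let $Z$ be the sum of
$X_{U_1}\cdots X_{U_t}$ over all ordered $t$-tuples of pairwise disjoint sets
(the empty set may be repeated). Disjoint sets are sampled independently, so
$\bE[Z]\leq\|\nu\|^t$.

Suppose a feasible $\lambda$ has total weight at least $\|\nu\|+2\alpha$. Any
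fewer than $t$ sets contain at most $tq$ coordinates, so the sets that intersect
them have $\lambda$-weight at most $tq\Gamma\leq\alpha$. Choosing
$U_1,\dots,U_t$ one at a time and using $X_U\geq\lambda_U$, we get
$Z\geq(\|\nu\|+\alpha)^t$. By Markov's inequality this has probability at most
$(\|\nu\|/(\|\nu\|+\alpha))^t\leq(1+\alpha)^{-t}$.
\end{proof}

\begin{lemma}\label{lem:lower-tail}
Suppose $\nu\langle T\rangle\leq\theta p^{|T|}$ for every nonempty $T$. Then for
all $\alpha,\Gamma>0$,
\[
\bP\big[\val_\Gamma(\nu,W)\leq\|\nu\|-2\alpha\big]
\leq 2^q\theta\Big(\frac1{\alpha^2}+\frac1{\alpha\Gamma}\Big).
\]
\end{lemma}

\begin{proof}
Let $Y_U$ be the sum of $X_{U'}$ over the sets $U'$ that intersect $U$. Grouping
these sets by $T=U\cap U'$ gives
\[
\bE[Y_U\mid U\subseteq W]\leq\sum_{\emptyset\neq T\subseteq U}
\nu\langle T\rangle p^{-|T|}\leq2^q\theta .
\]
Hence $\sum_U\bE[X_UY_U]\leq2^q\theta$, which has two consequences. First,
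$X=\sum_UX_U$ has mean $\|\nu\|$ and variance at most $2^q\theta$. Second,
$X'=\sum_UX_U\mathbf 1[Y_U>\Gamma]$ has mean at most $2^q\theta/\Gamma$.

The vector $\lambda_U=X_U\mathbf 1[Y_U\leq\Gamma]$ is feasible, because a
coordinate of a set $U$ with $Y_U\leq\Gamma$ carries load at most $Y_U$. Thus
$\val_\Gamma(\nu,W)\geq X-X'$. It remains to bound $\bP[X\leq\|\nu\|-\alpha]$ by
Chebyshev's inequality and $\bP[X'\geq\alpha]$ by Markov's inequality.
\end{proof}

\subsection{The Case Analysis}\label{subsec:cases}

Fix a $(q,\delta,c,s)$-robust algorithm for $(\cY,\cN)$, and let
$R:=(\delta n/(2B))^{1/N}$. We assume that $R>1$ until the proof of the theorem,
where the other case is disposed of.

\subsubsection{From Runs to Patterns}

For $r\in\{0,\dots,N\}$, define the \emph{kernel} $K_r:=\{v:w(v)>R^{-r}\}$. By
\eqref{eq:weights},
\begin{equation}\label{eq:kernels}
\emptyset=K_0\subseteq K_1\subseteq\dots\subseteq K_N,\qquad
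|K_r|\leq BR^r\leq\delta n/2.
\end{equation}
The \emph{level} of $v$ is the least $r$ with $v\in K_r$, or $N+1$ if there is
none. A coordinate of level $a$ has $w(v)\leq R^{1-a}$.

\begin{definition}
For $S\subseteq[n]$ with $|S|\leq q$, let $\pi(S)$ be the set of $a\in[N+1]$
with the following property: for some integer $b\geq a$, at least $b-a+1$
elements of $S$ have their levels in $[a,b]$.
\end{definition}

In words, the elements of $S$ occupy their own levels, and an element that finds
its level taken moves to the next free level below. For example, three elements
of level $5$ give the pattern $\{3,4,5\}$.

\begin{lemma}\label{lem:pattern}
The set $\pi(S)$ is a pattern on $N+1$ levels.
\end{lemma}

\begin{proof}
Take the least $a\in\pi(S)$ and an interval $[a,b]$ witnessing it. Repeat with
the least element of $\pi(S)$ larger than $b$, and so on. The resulting
intervals are disjoint and cover $\pi(S)$. Each contains the levels of at least
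as many elements of $S$ as it has integer points. Hence
$|\pi(S)|\leq|S|\leq q$.
\end{proof}

\subsubsection{The Diluteness Notion}

\begin{definition}
Let $r\in\{0,\dots,N\}$. A set $S$ is \emph{concentrated at $r$} if $\pi(S)$
covers link $r$, and \emph{dilute at $r$} otherwise. For $y\in\Sigma^n$, let
\[
\dil_r(y):=\sum_{S\text{ dilute at }r}\mu_y(S).
\]
For $z,x\in\Sigma^n$, the \emph{hybrid} $[z,x]_r$ agrees with $z$ on $K_r$ and
with $x$ elsewhere.
\end{definition}

Think of $x$ as the input and of $z$ as a candidate for it. The first lemma says
that a sample can check the candidate on the dilute runs, at all thresholds at
once.

\begin{lemma}[Dilute case lemma]\label{lem:dilute}
For every $\xi\in(0,1)$ there is $C=C(q,N,\xi)\geq2$ with the following
property. Suppose $p:=C^2B\log|\Sigma|/R\leq1$. There is a rule that, given
$(W,x|_W)$, declares each $z\in\Sigma^n$ \emph{plausible} or not, such that for
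every $x$, with probability at least $2/3$,
\begin{enumerate}[label=(\arabic*)]
\item $x$ is plausible, and
\item every plausible $z$ satisfies $\dil_r([z,x]_r)\geq\dil_r(z)-\xi$ for all
$r\in\{0,\dots,N\}$.
\end{enumerate}
\end{lemma}

The second lemma says that the concentrated runs cannot conceal the difference
between a YES input and a NO input at every threshold.

\begin{lemma}[Concentrated case lemma]\label{lem:concentrated}
There is $\xi=\xi(q,\delta,c,s)\in(0,1)$ with the following property. If
$\delta n\geq4(q+1)$, then for all $z\in\cY$ and $x\in\cN$, some
$r\in\{0,\dots,N\}$ satisfies $\dil_r([z,x]_r)<\dil_r(z)-\xi$.
\end{lemma}

Together they yield the upper bound.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) assuming Lemmas~\ref{lem:dilute} and~\ref{lem:concentrated}]
Take $\xi$ from Lemma~\ref{lem:concentrated}, and then $C$ and $p$ from
Lemma~\ref{lem:dilute}. We have
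\[
pn=C^2B\log|\Sigma|\cdot(2B/\delta)^{1/N}\,n^{1-1/N}.
\]
If $p>1$ or $\delta n<4(q+1)$, reading the whole input is within the claimed
bound. Otherwise $R>1$. We sample at rate $p$, and accept if and only if some
$z\in\cY$ is plausible. Suppose both conclusions of Lemma~\ref{lem:dilute} hold.
If $x\in\cY$, we accept by the first one. If $x\in\cN$, we reject by the second
one and Lemma~\ref{lem:concentrated}.
\end{proof}

\subsubsection{The Dilute Case}

The \emph{anchor} of $S$ at $r$ is the least $j\geq0$ such that
$S\cap K_r\subseteq K_j$. Thus $j\leq r$, and either $j=0$ or $S$ has an element
of level $j$. For $0\leq j\leq r\leq N$, let $\cF_{r,j}$ be the family of sets
that are dilute at $r$ and have anchor $j$. For $y\in\Sigma^n$, define a measure
\[
\nu^y_{r,j}(U):=\sum_{S\in\cF_{r,j},\ S\setminus K_r=U}\mu_y(S).
\]
Every $S$ in this sum is contained in $K_j\cup U$, so $\nu^y_{r,j}(U)$ depends
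only on $y|_{K_j\cup U}$. The sets in $\cF_{r,j}$ also avoid $K_r\setminus K_j$.
Therefore
\begin{equation}\label{eq:split}
\dil_r(y)=\sum_{j=0}^r\big\|\nu^y_{r,j}\big\|\qquad\text{and}\qquad
\nu_{r,j}^{[z,x]_r}=\nu_{r,j}^{[z,x]_j}.
\end{equation}

\begin{lemma}\label{lem:spread}
For every $y$ and every nonempty $T$, we have
$\nu^y_{r,j}\langle T\rangle\leq R^{-j-|T|}$.
\end{lemma}

\begin{proof}
We may assume that $T\subseteq S\setminus K_r$ for some $S\in\cF_{r,j}$, since
otherwise the left-hand side is zero. By \eqref{eq:weights}, it suffices to find
an element of $T$ whose level exceeds $b:=j+|T|$.

Suppose there is none, so that all levels of $T$ lie in $[r+1,b]$. This interval
has $b-r\leq|T|$ points, so $r+1\in\pi(S)$. If $j<r$, then $[r,b]$ also has at
most $|T|$ points, so $r\in\pi(S)$. If $j=r$, then either $r=0$, or $S$ has an
element of level $r$ and again $r\in\pi(S)$. In all cases $\pi(S)$ covers link
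$r$, contradicting the diluteness of $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dilute}]
Put
\[
\alpha:=\frac{\xi}{4(N+1)},\qquad L_j:=BR^j\log|\Sigma|\geq1,\qquad
\Gamma_j:=\frac1{CL_j}.
\]
We declare $z$ plausible if
\begin{equation}\label{eq:plausible}
\val_{\Gamma_j}\big(\nu^{[z,x]_j}_{r,j},W\big)>\big\|\nu^z_{r,j}\big\|-2\alpha
\qquad\text{for all }0\leq j\leq r\leq N.
\end{equation}
The left-hand side can be computed from $z$ and $(W,x|_W)$. We show that each of
the two conclusions fails with probability at most $1/6$ when $C$ is large.

\paragraph{The input is plausible.} For $z=x$, the measure on the left of
\eqref{eq:plausible} is $\nu^x_{r,j}$. Since $pR\geq1$, Lemma~\ref{lem:spread}
gives, for nonempty $T$,
\[
\nu^x_{r,j}\langle T\rangle\leq R^{-j}(pR)^{-|T|}p^{|T|}
\leq\frac{R^{-j}}{pR}\,p^{|T|}=\frac{\Gamma_j}{C}\,p^{|T|}.
\]
By Lemma~\ref{lem:lower-tail}, the inequality for $(r,j)$ fails with probability
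at most $2^q(\alpha^{-2}+\alpha^{-1})/C$. For large $C$ this is at most
$1/(6(N+1)^2)$, and we take a union bound over $(r,j)$.

\paragraph{Plausible strings have large dilute mass.} Fix $(r,j)$. As $z$
varies, the hybrid $[z,x]_j$ takes at most $|\Sigma|^{|K_j|}\leq2^{L_j}$ values,
by \eqref{eq:kernels}. By Lemma~\ref{lem:upper-tail}, the inequality
\begin{equation}\label{eq:no-overshoot}
\val_{\Gamma_j}\big(\nu^{[z,x]_j}_{r,j},W\big)<\big\|\nu^{[z,x]_j}_{r,j}\big\|+2\alpha
\end{equation}
therefore holds for all $z$, except with probability at most
$2^{L_j}(1+\alpha)^{1-\alpha CL_j/q}$. For large $C$ this is at most
$1/(6(N+1)^2)$, whatever the value of $L_j\geq1$.

Suppose \eqref{eq:no-overshoot} holds for all $z,r,j$, and let $z$ be plausible.
Then $\|\nu^{[z,x]_j}_{r,j}\|\geq\|\nu^z_{r,j}\|-4\alpha$ for all $j\leq r$.
Summing over $j$ and using \eqref{eq:split} gives
$\dil_r([z,x]_r)\geq\dil_r(z)-\xi$.
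\end{proof}

\subsubsection{The Concentrated Case}

\begin{proof}[Proof of Lemma~\ref{lem:concentrated}]
Let $\tau:=(\delta/4)^q$. Since $\sigma>0$ and $\sigma_q(N)>\sigma$, we can
choose $\xi>0$ so small that $\sigma':=\sigma-\xi/c$ satisfies
\begin{equation}\label{eq:xi}
\frac{1-\tau/2}{1-\tau}\,\sigma'>\sigma\qquad\text{and}\qquad
\Big(1-\frac\tau2\Big)\sigma'+\frac\tau2\,\sigma_q(N)>\sigma.
\end{equation}
Suppose that $z\in\cY$ and $x\in\cN$ satisfy
$\dil_r([z,x]_r)\geq\dil_r(z)-\xi$ for all $r$. We will deduce that
$\sigma_q(N+1)>\sigma$, contrary to the definition of $N$.

Let $A:=\acc(z)\geq c$. Let $\cD$ be the distribution of $\pi(S)$ when $S$ is
drawn from $\mu_z/A$, and let $\beta_r$ be the probability that $\cD$ covers
link $r$. Thus $\dil_r(z)=A(1-\beta_r)$.

\paragraph{Step 1: every link is covered often.} The hybrid $[z,x]_r$ is within
distance $\delta n/2$ of $x$. By robustness,
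\[
s\geq\acc([z,x]_r)\geq\dil_r([z,x]_r)\geq c(1-\beta_r)-\xi .
\]
Hence $\beta_r\geq\sigma'$ for all $r$.

\paragraph{Step 2: the last link is covered more often.} Let $y:=[z,x]_N$. Let
$J\subseteq[n]$ be a uniformly random set of size $\lfloor\delta n/2\rfloor$,
and put $\rho:=|J|/n$. Let $y'$ agree with $z$ on $K_N\cup J$ and with $x$
elsewhere. Since $y'$ is within distance $\delta n$ of $x$, we always have
$\acc(y')\leq s$.

A set $S$ that is dilute at $N$ has at most one element outside $K_N$, because
two elements of level $N+1$ would put both $N$ and $N+1$ into $\pi(S)$. For such
a set,
\[
\bE[\mu_{y'}(S)]=(1-\rho)\mu_y(S)+\rho\,\mu_z(S).
\]
(If $S\subseteq K_N$, then $y$, $y'$ and $z$ all agree on $S$.) For any other
set $S$ of size at most $q$, we have
$\bP[S\subseteq J]\geq((|J|-q)/n)^q\geq\tau$, and so
$\bE[\mu_{y'}(S)]\geq\tau\mu_z(S)$. Summing over all sets,
\begin{align*}
s\geq\bE[\acc(y')]&\geq(1-\rho)\,\dil_N(y)+\rho\,\dil_N(z)+\tau A\beta_N\\
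&\geq A(1-\beta_N)-\xi+\tau A\beta_N\ \geq\ c\big(1-(1-\tau)\beta_N\big)-\xi .
\end{align*}
Hence $\beta_N\geq\sigma'/(1-\tau)$.

\paragraph{Step 3: a strategy on $N+1$ levels.} Let $\cD^*$ be an optimal
strategy on $N$ levels. It covers each of the links $0,\dots,N-1$ with
probability at least $\sigma_q(N)$. By Lemma~\ref{lem:pattern}, the mixture
$(1-\tau/2)\cD+(\tau/2)\cD^*$ is a strategy on $N+1$ levels. By Step 2 and the
first inequality in \eqref{eq:xi}, it covers link $N$ with probability greater
than $\sigma$. By Step 1 and the second inequality, the same is true of every
other link. Thus $\sigma_q(N+1)>\sigma$.
\end{proof}

\section{Lower Bound for Testers}\label{sec:lower}

In this section we prove Theorem~\ref{thm:main}(2), using an iterated version of
Shamir's secret sharing \cite{Sha79}. Let $\cD^*$ be an optimal strategy on $N$
levels, fix $\eta\in(0,1)$, and put
\[
\varepsilon:=\sigma/\sigma_q(N)<1,\qquad\delta:=(1-\varepsilon)/2,\qquad
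d:=\lceil2/\eta\rceil .
\]
Choose a finite field $\bF$ with $Nd/(|\bF|-1)\leq\delta$. The alphabet $\Sigma$
is the set of univariate polynomials over $\bF$ of degree at most $d$.

Let $R$ be a large multiple of $|\bF|-1$. The coordinates are the non-root nodes
of a complete $R$-ary tree of depth $N$, so $n\geq R^N$. Give each of them a
label $t_u\in\bF\setminus\{0\}$, using every label equally often within each set
of siblings.

\begin{definition}
For $b\in\{0,1\}$, let $\Pi_b$ be the set of strings $x$ that satisfy the
following \emph{constraint} at each node $u$. If $u$ has depth $1$, then
$x_u(0)=b$. If $u$ has a non-root parent $v$, then $x_u(0)=x_v(t_u)$.
\end{definition}

\begin{proposition}\label{prop:tree}
The following statements hold.
\begin{enumerate}[label=(\arabic*)]
\item The property $\Pi_0$ has a non-adaptive $q$-query $\varepsilon$-tester
with acceptance probabilities $(c,s)$.
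\item Every member of $\Pi_1$ is $(\varepsilon+\delta)$-far from $\Pi_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The tester rejects outright with probability $1-c$. Otherwise it picks a
uniformly random path $u_1,\dots,u_N$ from depth $1$ to a leaf and an
independent pattern $\pi\sim\cD^*$, and it queries $u_r$ for $r\in\pi$. For
every link $r$ covered by $\pi$, it knows enough to check the constraint at
$u_{r+1}$. It accepts if all these checks pass. Members of $\Pi_0$ are accepted
with probability $c$.

Given any $x$, call a node \emph{spoiled} if the constraint fails at that node
or at an ancestor. Rewriting the spoiled nodes from the top down produces a
member of $\Pi_0$. The fraction of spoiled nodes is largest among the leaves. So
if $x$ is $\varepsilon$-far from $\Pi_0$, then the random path contains a failed
constraint with probability at least $\varepsilon$. The corresponding link is
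covered with probability at least $\sigma_q(N)$. Hence $x$ is accepted with
probability at most $c(1-\varepsilon\sigma_q(N))=s$.

For the second statement, let $x\in\Pi_0$ and $x'\in\Pi_1$. They differ at every
node of depth $1$. If they differ at a node, then they differ at all but a
$d/(|\bF|-1)$ fraction of its children, since two distinct polynomials in
$\Sigma$ agree on at most $d$ points. So at every depth they differ on at least
a $1-\delta=\varepsilon+\delta$ fraction of the nodes.
\end{proof}

Let $\cD_b$ be the distribution on $\Pi_b$ obtained by going down the tree and
choosing each $x_u$ uniformly among the polynomials with the value at $0$ that
the constraint prescribes.

\begin{lemma}\label{lem:hiding}
If $p\leq R^{-1-\eta}$ and $R$ is large enough, then the distributions of
$(W,x|_W)$ under $x\sim\cD_0$ and $x\sim\cD_1$ have total variation distance at
most $2R^{-\eta}$.
\end{lemma}

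\begin{proof}
Given $W$, define from the bottom up that a node is \emph{exposed} if it belongs
to $W$ or has more than $d$ exposed children. We claim that if $u$ is not
exposed, then the joint distribution of the sampled symbols in the subtree of
$u$ does not depend on the prescribed value $x_u(0)$.

This is trivial for a leaf. For an inner node $u$, the symbol $x_u$ is not
sampled, and the subtrees of the children are independent given $x_u$. By
induction, the unexposed children contribute distributions that do not depend on
$x_u$. The exposed children depend on $x_u$ only through its values at no more
than $d$ nonzero points. The joint distribution of these values does not depend
on $x_u(0)$, which proves the claim. In particular, if no node of depth $1$ is
exposed, then $x|_W$ has the same distribution for $b=0$ and $b=1$.

Let $e_r$ be the probability that a given node of depth $r$ is exposed. Then
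$e_N=p$ and $e_r\leq p+(Re_{r+1})^{d+1}$. Since $\eta(d+1)>1+\eta$, we have
$(2R^{-\eta})^{d+1}\leq R^{-1-\eta}$ for large $R$. By induction,
$e_r\leq2R^{-1-\eta}$ for all $r$. So some node of depth $1$ is exposed with
probability at most $2R^{-\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By Proposition~\ref{prop:tree}, the property $\Pi_0$ has the required tester,
and any $(\varepsilon+\delta)$-tester for it distinguishes $\cD_0$ from $\cD_1$
with advantage at least $1/3$. For large $R$, Lemma~\ref{lem:hiding} shows that
a sample-based one needs more than
$nR^{-1-\eta}\geq n^{1-(1+\eta)/N}\geq n^{1-1/N-\eta}$ samples.
\end{proof}

\section{Relaxed Locally Decodable Codes}

\subsection{Lower Bound}

The passage from samples to length is the entropy argument of \cite{GGS26b}.

\begin{proof}[Proof of Theorem~\ref{thm:rldc-lower}]
For $i\in[k]$, consider the algorithm that accepts when the decoder outputs $1$
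on index $i$. It is a $(q,\delta,c,s)$-robust algorithm for
$\cY=\{C(x):x_i=1\}$ and $\cN=\{C(x):x_i=0\}$. Theorem~\ref{thm:main}(1)
therefore gives a rule that recovers $x_i$ from $(W,C(x)|_W)$ with probability
at least $2/3$. The sampling rate $p$ in its proof does not depend on $i$.

Let $X$ be a uniformly random message. By Fano's inequality and subadditivity,
$H(X\mid W,C(X)|_W)\leq h_2(1/3)\,k$, where $h_2$ is the binary entropy
function. Since $W$ is independent of $X$, the sample carries at most
$\bE|W|\cdot\log|\Sigma|$ bits of information about $X$. Hence
\[
(1-h_2(1/3))\,k\leq pn\log|\Sigma|
=O\big(B^{1+1/N}\log^2|\Sigma|\cdot n^{1-1/N}\big).\qedhere
\]
\end{proof}

\subsection{A Matching Construction}

We combine Reed--Muller decoding along lines with a hierarchy of sub-messages in
the spirit of \cite{BGHSV06}. What matters here is that each level costs only
one query.

\begin{proof}[Proof of Theorem~\ref{thm:rldc-upper}]
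Let $\cD^*$ be an optimal strategy on $N$ levels, and choose $\zeta>0$ with
$(1-\zeta)\sigma_q(N)\geq\sigma$. Put $\delta:=\zeta/(2N)$ and $M:=N-1$. Fix an
integer $\ell>2/\eta$. For a large integer $m$, let $h:=m^\ell$ and $d:=mh$. Let
$\bF$ be a field with $2Nd/\zeta\leq|\bF|-1=O(d)$, let $H\subseteq\bF$ have size
$h$, and put $D:=\bF^m$.

\paragraph{Construction.} A message is a function $x:(H^m)^M\to\{0,1\}$, so
$k=h^{mM}$. Let $F:D^M\to\bF$ be its extension to a polynomial of degree less
than $h$ in each variable. Symbols are univariate polynomials of degree at most
$d$. Since $m\leq\log k$, they have $\mathrm{polylog}(k)$ bits. The codeword has
$N$ layers.
\begin{itemize}
\item For $j\leq M$, layer $j$ contains the polynomial
\[t\mapsto F(z_1,\dots,z_{j-1},\,i_j+tu,\,i_{j+1},\dots,i_M)\]
for all $z_1,\dots,z_{j-1},u\in D$ and $i_j,\dots,i_M\in H^m$.
\item Layer $N$ contains $|D|$ copies of the constant polynomial
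$F(z_1,\dots,z_M)$ for all $z_1,\dots,z_M\in D$.
\end{itemize}
Each layer has at most $|D|^N$ symbols, and layer $N$ has exactly that many.
Since $|D|=h^{m(1+1/\ell+o(1))}$, the length satisfies
$n\leq N|D|^N\leq k^{N/(N-1)+\eta}$ for large $m$.

\paragraph{The chain of checks.} Given an index $i=(i_1,\dots,i_M)$, choose
$u_j\in D$ and $t_j\in\bF\setminus\{0\}$ uniformly and independently, and put
$z_j:=i_j+t_ju_j$. For $j\leq M$, let $g_j$ be the received symbol in layer $j$
at the address $(z_1,\dots,z_{j-1},u_j,i_j,\dots,i_M)$. Let $g_N$ be a random
one of the received copies at $(z_1,\dots,z_M)$. For a bit $b$, we say that link
$0$ \emph{holds} if $g_1(0)=b$, and that link $j\geq1$ \emph{holds} if
$g_{j+1}(0)=g_j(t_j)$. For the codeword of $x$ and $b=x_i$, all links hold.

Now let the received word be within distance $\delta n$ of this codeword, and
let $b=1-x_i$. Write $g_j^*$ for the uncorrupted symbols. If all links hold,
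then $g_1\neq g_1^*$. Consequently, either $g_N\neq g_N^*$, or some $j\leq M$
has $g_j\neq g_j^*$ and $g_j(t_j)=g_j^*(t_j)$. The position of $g_N$ is uniform
in layer $N$, so the first event has probability at most $N\delta=\zeta/2$. The
address of $g_j$ is independent of $t_j$, so the second has probability at most
$Md/(|\bF|-1)\leq\zeta/2$. Thus some link fails with probability at least
$1-\zeta$.

Let $T_b$ be the test that draws an independent $\pi\sim\cD^*$, queries $g_j$
for $j\in\pi$, and passes if all covered links hold. We have shown that
$T_{x_i}$ always passes on the codeword, while $T_{1-x_i}$ passes on any nearby
word with probability at most $1-(1-\zeta)\sigma_q(N)\leq s/c$.

\paragraph{The decoder.} The decoder selects each pattern $\pi$ that contains
$1$ with probability $c\,\cD^*(\pi)$, and in that case it sets $b:=g_1(0)$. It
selects each other pattern with probability $2c\,\cD^*(\pi)$, and in that case
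it chooses $b\in\{0,1\}$ uniformly. It outputs $b$ if $b$ is a bit and all
covered links hold. In every other case, including when no pattern is selected,
it outputs $\bot$.

A pattern contains $1$ exactly when it covers link $0$, so
$\bP_{\cD^*}[1\in\pi]\geq\sigma$. The selection probabilities thus add up to at
most $c(2-\sigma)=c+s\leq1$, and the decoder is well defined. It makes at most
$q$ non-adaptive queries. On every word, it outputs each bit $b$ with
probability exactly $c\cdot\bP[T_b\text{ passes}]$. This gives the required
bounds $c$ and $s$.
\end{proof}

\section{Open Problems}

The hard properties of Section~\ref{sec:lower} use an alphabet whose size
depends on $\eta$, and a proximity parameter that may be close to $1$.
Theorem~\ref{thm:main} therefore does not rule out better exponents for
restricted families of testers.

\begin{problem}
What is the optimal exponent for $\Sigma=\{0,1\}$, as a function of $q$ and
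$\varepsilon$?
\end{problem}

For codes over constant-size alphabets, a gap remains between
Theorem~\ref{thm:rldc-lower} and the known constructions. For three queries, the
optimal exponent lies between $3/2$ and the value $2$ achieved in \cite{GMWZ26}.

\begin{problem}
Can the length in Theorem~\ref{thm:rldc-upper} be attained over a constant-size
alphabet?
\end{problem}

Finally, our bound for adaptive algorithms loses a factor polynomial in
$|\Sigma|$. This affects the exponent once $|\Sigma|=n^{\Omega(1)}$.

\begin{problem}
Does adaptivity change the optimal exponent when symbols have
$\mathrm{polylog}(n)$ bits?
\end{problem}

\appendix
\section{Proof of Proposition~\ref{prop:game}}\label{app:game}

\begin{proof}[Proof of Proposition~\ref{prop:game}]
For $L\leq q$, the pattern $[L]$ covers every link. So $\sigma_q(L)=1$, and
$N\geq q$. For $L\geq q$, we claim that
\begin{equation}\label{eq:game-bounds}
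\frac{q-1}{L}\leq\sigma_q(L)\leq\frac{q-1}{L-1}.
\end{equation}
For the upper bound, a pattern covers at most $q-1$ of the $L-1$ links
$1,\dots,L-1$. For the lower bound, arrange $[L]$ in a cycle and take $q$
consecutive levels from a uniformly random starting point. Each cyclically
adjacent pair is included with probability at least $(q-1)/L$, and including the
pair $\{L,1\}$ covers link $0$.

By \eqref{eq:game-bounds}, we have $\sigma_q(L)>\sigma$ whenever
$L<(q-1)/\sigma$, and $\sigma_q(L)\leq\sigma$ whenever $L-1\geq(q-1)/\sigma$.
This proves the general bounds on $N$.

Now let $\sigma=1/2$, so that $N\in\{2q-3,2q-2\}$. For $q=2$ we get $N=2$,
because $N\geq q$. For $q\geq3$, split $2q-2$ levels into two blocks of $q-1$
consecutive levels, and consider the $2(q-2)$ links that lie inside a block. A
pattern contained in one block covers at most $q-2$ of them. A pattern that
meets both blocks covers at most $|\pi|-2\leq q-2$ of them. Hence
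$\sigma_q(2q-2)\leq1/2$, and $N=2q-3$.
\end{proof}

The values in Remark~\ref{rem:steps} follow in the same way. The two patterns
$\{1,\dots,q\}$ and $\{q,\dots,2q-1\}$ show that $\sigma_q(2q-1)\geq1/2$. With
\eqref{eq:game-bounds}, this gives $N=2q-1$ when
$\frac{q-1}{2q-1}\leq\sigma<\frac12$. Finally, \eqref{eq:game-bounds} gives
$N=q$ when $\sigma\geq1-\frac1q$.

\end{document}
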